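\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{as}[thm]{Assumption}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\bD}{\mathbf D}
\newcommand{\sy}{\mathsf y}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Asymptotic completeness in a magnetic field]{Asymptotic Completeness for Atoms, Ions and Four-body Coulomb Systems in a Constant Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove asymptotic completeness for a class of $N$-body Coulomb systems in a constant magnetic field which have neutral subsystems. The class contains all atoms and atomic ions with a nucleus of finite mass, all positive ions of diatomic molecules, and all systems of at most four charged particles, in particular the hydrogen molecule. Nothing is assumed about the masses, the field strength or the spectra of the subsystems. The proof rests on a propagation estimate for the two-cluster channels in which a neutral cluster moves across the field. For arbitrary charges we reduce asymptotic completeness to a statement about states with zero velocity along the field.
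\end{abstract}

\section{Introduction}
Let $H$ be the Hamiltonian of $N$ charged particles in $\R^3$ which interact by Coulomb forces and move in a constant magnetic field. For the systems named in the abstract we prove that every solution of the Schr\"odinger equation satisfies
$$\lim_{t\to\infty}\Big\|e^{-itH}\psi-\sum_aU_a(t)\psi_a\Big\|=0 .$$
Here $a$ runs over the cluster decompositions, every cluster of $a$ is bound in the state $\psi_a$, and $U_a(t)$ is the evolution of independent clusters with Dollard's logarithmic phase. This property is called asymptotic completeness.

Without a field it was proved by Sigal and Soffer \cite{SS} for short-range potentials and by Derezi\'nski \cite{De} for long-range potentials including the Coulomb potential (see also Graf \cite{Gr}, Yafaev \cite{Ya}, Derezi\'nski--G\'erard \cite{DG} and, for the stationary theory, Skibsted \cite{Sk2}). G\'erard and \L aba \cite{GL1,GL2} extended it to a constant magnetic field under the hypothesis that no proper subsystem is neutral. They also treated three-body Coulomb systems with neutral pairs \cite{GL3}, and their theory is collected in \cite{GL4}. Adachi \cite{Ad} treated one charged and $N-1$ neutral particles with short-range forces. To our knowledge the problem has remained open for the Coulomb systems with $N\geq4$ that have a neutral proper subsystem. The scattering of an electron by a helium atom and the collision of two hydrogen atoms are examples.

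The reason is that charged and neutral clusters move differently. A charged cluster is tied to a field line and can escape only along the field, where the kinetic energy is quadratic. A neutral cluster also moves across the field. Its energy is a function $\lambda(k)$ of its pseudomomentum, and $\lambda$ is neither explicit nor convex. Thus the thresholds for the motion along the field fill intervals, and the convexity arguments of \cite{Gr,Ya} say nothing about the transversal motion.

Our proof has three steps. First we show, for arbitrary charges, that completeness follows if the states with zero asymptotic velocity along the field are bound states. This step adapts Derezi\'nski's method. The additional point is that electric charge spreads across the field at most diffusively, although the particles may move linearly. Secondly we show that a state with zero velocity along the field, if it is not bound, must contain in time average a neutral cluster on a smooth energy band with nonzero velocity. Thirdly we prove a propagation estimate which excludes such a cluster. As in Ashida's estimates for two-cluster channels \cite{As}, which were our starting point, we project the solution onto the eigenfunction of the cluster and regard the intercluster potential as a source. The source decays like the inverse square of the distance because the cluster is neutral. Collisions far from the origin are ruled out by the conservation of angular momentum.

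In sec.~2 we fix the notation and state the results. The three steps are carried out in sec.~3, sec.~4 and sec.~5. In sec.~6 we discuss the systems which remain open.

\section{Some preliminaries and main results}
The particles have masses $m_j>0$, charges $q_j\neq0$ and positions $x_j=(y_j,z_j)\in\R^2\times\R$. The field has strength $B>0$ and is parallel to the last axis. We write $y^\perp=(-y^2,y^1)$ and $\pi_j=-i\nabla_{y_j}-\frac12q_jBy_j^\perp$. The center of mass along the field is removed: $z$ lies in $Z=\{\sum m_jz_j=0\}$ with the metric $\sum m_jz_j^2$, and $p=-i\nabla_Z$. On $\cH=L^2(\R^{2N}\times Z)$ we set
$$H=\sum_j\frac{\pi_j^2}{2m_j}+\frac{p^2}2+\sum_{i<j}V_{ij},\qquad V_{ij}=\frac{q_iq_j}{|x_i-x_j|}.$$
By the Hardy and diamagnetic inequalities $H$ is self-adjoint on the domain of the kinetic energy, and all polynomials of degree two in $\pi_j$ and $p$ are $H$-bounded. The pseudomomentum and the angular momentum
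\begin{equation}\label{KL}
K=\sum_j\pi_j+B\sum_jq_jy_j^\perp,\qquad L=\sum_jy_j^\perp\cdot\pi_j+\frac B2\sum_jq_j|y_j|^2
\end{equation}
commute with $H$, and $L$ commutes with $K^2$. We write $1(\cdots)$ for characteristic functions and $\lesssim$ for inequalities up to a constant.

A cluster is a nonempty set $C$ of particles. We define $Z^C$, $\cH^C$, $H^C$ and $K_C$ as above. Its charge is $Q_C$, its center of mass is $(Y_C,z_C)$, and $|x^C|$, $|y^C|$ are the diameters of $\{x_j\}_{j\in C}$, $\{y_j\}_{j\in C}$. The total charge is $Q$. We recall the separation of the center of mass from Avron--Herbst--Simon \cite{AHS}.

If $Q_C\neq0$, the components of $K_C$ are canonically conjugate up to a factor. Then $\cH^C=L^2(\R)\otimes\cG^C$, where $K_C$ acts on the first factor and $H^C=1\otimes h^C$.

If $Q_C=0$, we multiply by $\exp(\frac i2BY_C\cdot\sum_Cq_jy_j^\perp)$ and take the Fourier transform in $Y_C$. This gives
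$$\cH^C=L^2(\R^2_k;\cG^C),\quad K_C=k,\quad Y_C=i\nabla_k,\quad H^C=\int^\oplus h^C(k)\,dk .$$
The operator $h^C(k)$ is a polynomial in $k$ with a fixed domain, and $\nabla h^C=\sum_C\pi_j/\sum_Cm_j$. A rotation of $k$ changes $h^C(k)$ by a unitary equivalence.

In both cases the $\pi_j$ and the relative coordinates act on $\cG^C$, and $1(|x^C|\leq R)(h^C+i)^{-1}$ is compact. The projection $\Pi^C$ onto the \emph{bound states} is the projection onto the pure point subspace of $h^C$, taken for each $k$ if $Q_C=0$.

For a cluster decomposition $a$ let $Z_a\subset Z$ consist of the vectors which are constant on each cluster, and let $Z^a$ be its orthogonal complement. We write $z=z_a+z^a$ and $p=p_a+p^a$, and $p_C$ is the velocity of $z_C$. Let $I_a$ be the sum of the potentials between different clusters. Then
$$\cH=L^2(Z_a)\otimes\bigotimes_{C\in a}\cH^C,\qquad H_a:=H-I_a=\frac{p_a^2}2+\sum_{C\in a}H^C .$$
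We set $\Pi^a=1\otimes\bigotimes_C\Pi^C$ and
$$U_a(t)=\exp\Big(-itH_a-i\log t\sum_{\{C,C'\}\subset a}\frac{Q_CQ_{C'}}{|p_C-p_{C'}|}\Big),$$
where the sum is over pairs of different clusters.

\begin{defin}
A cluster is \emph{definite} if all its charges have the same sign, or if one of them is opposite in sign to all the others and larger in modulus than their sum.
\end{defin}

Subsets of a definite cluster are definite, and a definite cluster is not neutral.

\begin{as}\label{ass}
Either the complement of every neutral proper subsystem is definite, or $N\leq4$.
\end{as}

\begin{rem}\label{examples}
The first alternative holds if there is no neutral proper subsystem. It holds if exactly one particle is positive (atoms and atomic ions of any charge) or exactly one is negative. It also holds if exactly two particles are positive and $Q>0$ (positive diatomic ions). For $N\leq4$ it fails only if the system consists of two neutral pairs; we call this the \emph{two-atom case}. The assumption is inherited by subsystems. It implies that a neutral proper subsystem has no smaller neutral subsystem.
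\end{rem}

Our main theorem is the following.

\begin{thm}[asymptotic completeness]\label{main}
Suppose Assumption \ref{ass}. Then the strong limits
$$\Omega_a=\lim_{t\to\infty}e^{itH}U_a(t)\Pi^a$$
exist, their ranges are mutually orthogonal, and $\bigoplus_a\Ran\Omega_a=\cH$. If $Q\neq0$, then $H$ has no singular continuous spectrum.
\end{thm}

The result for $t\to-\infty$ follows by complex conjugation combined with a reflection of the plane. For identical particles one restricts to the subspace with the appropriate symmetry.

We say that $z/t\to0$ along a family $\phi(t)$ if $1(|z|\geq\epsilon t)\phi(t)\to0$ for every $\epsilon>0$. Let $\Pi_0^C$ be the projection onto the vectors $\phi\in\cH^C$ such that $z/t\to0$ along $e^{-itH^C}\phi$, and let $\Pi_0^a=1\otimes\bigotimes_C\Pi_0^C$. Clearly $\Pi^C\leq\Pi_0^C$. For the whole system we write $\Pi$ and $\Pi_0$.

\begin{thm}\label{reduction}
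For arbitrary $N$ and arbitrary charges the strong limits of $e^{itH}U_a(t)\Pi_0^a$ exist, their ranges are mutually orthogonal, and the sum of the ranges is $\cH$.
\end{thm}

\begin{thm}\label{zero}
Suppose Assumption \ref{ass}. Then $\Pi_0=\Pi$.
\end{thm}

Theorem \ref{main} follows from Theorem \ref{reduction} and from Theorem \ref{zero} applied to every subsystem. For its last assertion note that $H\Omega_a=\Omega_aH_a$ and that $H_a$ is absolutely continuous if $a$ has at least two clusters.

\section{Proof of Theorem \ref{reduction}}
Lemmas \ref{convex}--\ref{Der} follow the method of Graf \cite{Gr} and Derezi\'nski \cite{De}. We include the proofs to show that they need no control of the transversal motion.

A smooth function $\varphi$ on $Z$ is \emph{admissible} if for some $\epsilon>0$ and all $i,j$ the $i$th and $j$th components of $\nabla\varphi$ agree on $\{|z_i-z_j|<\epsilon\}$. We set $m_\varphi=\varphi-z\cdot\nabla\varphi$, so that $\varphi''z=-\nabla m_\varphi$.

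\begin{lem}\label{convex}
For $\epsilon>0$ there is an admissible convex function $\rho=\rho_\epsilon$ with the following properties.
\begin{itemize}
\item[(1)] $|z|\leq\rho\lesssim\langle z\rangle$, all derivatives of $\rho$ of positive order are bounded, and $m_\rho$ and all its derivatives are $O(\langle z\rangle^{-1})$.
\item[(2)] If $J\in C_0^\infty(Z)$ is admissible, then $\pm J''\leq M\rho_\epsilon''$ for some $\epsilon,M>0$.
\end{itemize}
The admissible functions in $C_0^\infty(Z)$ are dense in $C_0(Z)$.
\end{lem}
\begin{proof}
By Graf's construction \cite[Section 5.2]{DG} there are numbers $\alpha_a\geq0$ with the following property. If $a$ maximizes $|z_a|^2+\epsilon^2\alpha_a$, then $|z^a|\lesssim\epsilon$, and $|z_i-z_j|\gtrsim\epsilon$ for $i,j$ in different clusters of $a$. Let
$$\rho^0=\max_a(1+|z_a|^2+\epsilon^2\alpha_a)^{1/2},\qquad\rho=\rho^0*\eta,$$
where $\eta$ is an even mollifier supported in a ball whose radius is a small multiple of $\epsilon$. Then $\rho$ is convex. Where $a$ is the maximizer we have $\nabla\rho^0=z_a/\rho^0\in Z_a$, so $\rho$ is admissible. Moreover $\nabla\rho^0-z/\langle z\rangle$ and $m_{\rho^0}$ are $O(\langle z\rangle^{-1})$. Hence (1) follows from $m_\rho=m_{\rho^0}*\eta-\sum_l\partial_l\rho^0*(z_l\eta)$ and $\int z_l\eta=0$.

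Let $\sigma_a$ be the mollified characteristic function of the set where $a$ is the maximizer, and let $\mathrm{pr}_a$ be the projection onto $Z_a$. Then $\sum\sigma_a=1$ and $\rho''\gtrsim\langle z\rangle^{-3}\sum\sigma_a\mathrm{pr}_a$. For small $\epsilon$ we have $J''=\mathrm{pr}_aJ''\mathrm{pr}_a$ on $\supp\sigma_a$, which gives (2). Finally, functions of $\nabla\rho_\epsilon$ are admissible, and $\nabla\rho_\epsilon\to z/\langle z\rangle$ uniformly as $\epsilon\to0$. This gives the density.
\end{proof}

Let $\mathcal U_a$ be the class of evolutions $U(t)$, $t\geq1$, generated by $H_a+I(t)$, where $I$ is a real function with $|\partial_t^l\partial_x^\alpha I|\lesssim t^{-1-l-|\alpha|}$. We denote the Heisenberg derivative by $\bD$. For real $f\in C_0^\infty(\R)$ we write $f$ also for $f(H_a)$. Then $\bD f=O(t^{-2})$ as an operator from $\cH$ to $\cD(H_a)$, also after conjugation by $\langle z\rangle$. The evolution $U(t)$ is uniformly bounded on $\cD(H_a)$, and $\|\langle z\rangle U(t)\phi\|\lesssim t$ for $\phi\in C_0^\infty$.

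Let $\varphi$ be one of the functions $\rho$, $J$ of Lemma \ref{convex} and $0<\delta\leq1$. Set $\varphi_t=t^\delta\varphi(z/t^\delta)$. With all coefficients evaluated at $z/t^\delta$ we have
\begin{equation}\label{second}
\begin{split}
\gamma_\varphi&:=\bD\varphi_t=\Re(\nabla\varphi\cdot p)+\delta t^{\delta-1}m_\varphi,\\
\bD\gamma_\varphi&=t^{-\delta}q_\varphi+O(t^{-2\delta}+t^{\delta-2}(1-\delta)),\qquad q_\varphi=\Big(p-\frac{\delta z}t\Big)\cdot\varphi''\Big(p-\frac{\delta z}t\Big).
\end{split}
\end{equation}
The remainder is $-\delta(1-\delta)t^{\delta-2}m_\varphi-\frac14t^{-3\delta}\Delta^2\varphi$ minus the derivative of the potentials in the direction $\nabla\varphi$. The latter is $O(t^{-2\delta})$ by admissibility.

We use the standard criterion for the existence of limits. A family of forms $c(t)\geq0$ is \emph{integrable along $U$} if $\int c(t)[U(t)\phi]\,dt\lesssim\|\phi\|^2$. This holds if $c$ is, up to a term with integrable norm, the Heisenberg derivative of a bounded family. Suppose that the derivative of $\langle U_2\phi',\Phi(t)U_1\phi\rangle$ is a linear combination of terms $c(t)[f_2U_2\phi',f_1U_1\phi]$, where $f_ic f_i$ is integrable along $U_i$, plus a term bounded by $\|\phi'\|$ times an integrable function. Then $U_2^*\Phi U_1\phi$ converges by the Cauchy--Schwarz inequality.

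\begin{lem}\label{velocity}
There is a vector $p^+$ of commuting self-adjoint operators such that $e^{itH}J(z/t)e^{-itH}\to J(p^+)$ strongly for $J\in C_0(Z)$. If $J\in C_0^\infty(Z)$ is admissible, $U\in\mathcal U_a$, and $I(t)=I_a$ for $z/t$ near $\supp J$, then $U(t)^*J(z/t)e^{-itH}$ and its adjoint converge strongly.
\end{lem}
\begin{proof}
Take $\delta=1$, and let $U_1,U_2$ be any two of $U$ and $e^{-itH}$, possibly equal. By \eqref{second}, $t^{-1}fq_\varphi f$ is integrable along both evolutions for the convex functions $\varphi=M\rho\pm J$. Hence $U_2^*f_2\gamma_Jf_1U_1$ converges strongly, where $f_i$ is the energy cutoff of $U_i$. The operator $\gamma_J$ is uniformly bounded from the operator domains to the form domain. So we may remove the cutoffs, and $U_2^*\gamma_JU_1\phi$ converges for $\phi\in\cD(H)$.

Since $\gamma_J=\bD(tJ(z/t))$, the vector $U_1^*J(z/t)U_1\phi$ has the same limit as $U_1^*\gamma_JU_1\phi$. Thus $(\gamma_J-J(z/t))U_1\phi\to0$, and all the stated limits exist for admissible $J$. By density they define a representation of $C_0(Z)$. It is nondegenerate because $\|\langle z\rangle e^{-itH}\phi\|\lesssim t$ on a dense set.
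\end{proof}

\begin{lem}\label{Der}
Let $U_1,U_2\in\mathcal U_a$ with potentials satisfying $|I_1(t)-I_2(t)|\lesssim t^{-1}\min(|z^a|/t,1)$. If $z^a/t\to0$ along $U_1(t)\psi$, then $U_2(t)^*U_1(t)\psi$ converges.
\end{lem}
\begin{proof}
We use \eqref{second} with $\delta=2/3$ for the function $\rho(z^a)$ obtained by adding the functions of Lemma \ref{convex} for the clusters of $a$. Write $\gamma=\gamma_\rho$ and $q=q_\rho$. Let $f_0,f\in C_0^\infty(\R)$ with $ff_0=f_0$, and set
$$b=f\gamma f,\qquad c=t^{-2/3}fqf\geq0 .$$
Then $b$ is bounded and $\bD b=c+O(t^{-4/3})$. By Lemma \ref{convex}(1), $\gamma$ and $q$ are differential operators whose coefficients are functions of $z^a/t^{2/3}$ bounded with all derivatives. By admissibility they do not differentiate $V_{ij}$ where $|z_i-z_j|\lesssim t^{2/3}$. Hence $[f,\gamma]$, $[f,q]$ and $f[\gamma,q]f$ are $O(t^{-2/3})$, and $[b,c]=O(t^{-4/3})$.

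Let $F_0=1$ on $(-\infty,1]$, $F_0=0$ on $[2,\infty)$ and $F_0'=-F_1^2$ with $F_1\in C_0^\infty(\R)$. For a bounded self-adjoint family $\beta$ the Fourier transform gives
$$\bD F_0(\beta)=-F_1(\beta)(\bD\beta)F_1(\beta)+O(\|[\beta,\bD\beta]\|).$$
Put $\kappa=1/12$ and $F=F_0(t^\kappa b)$. For both evolutions we obtain
\begin{equation}\label{DF}
\bD F=-\tilde c+O(t^{-7/6}),\qquad\tilde c=F_1(t^\kappa b)(t^\kappa c+\kappa t^{\kappa-1}b)F_1(t^\kappa b)\geq0 .
\end{equation}

\emph{Step 1: $(1-F)U_1\psi\to0$.} Since $\bD b\geq-O(t^{-4/3})$, the operator $U_1^*bU_1$ has a strong limit $b^+$. For $\phi\in C_0^\infty$ the derivative of $U_1^*f\rho_tfU_1\phi$ is $U_1^*bU_1\phi+O(t^{-1})$. Therefore
$$\langle\psi,b^+\phi\rangle=\lim\langle fU_1\psi,t^{-1}\rho_tfU_1\phi\rangle=0,$$
because $z^a/t\to0$ along $fU_1\psi$ and $t^{-1}\rho_tfU_1\phi$ is bounded. So $b^+\psi=0$. For fixed $s$ we have $\bD F_0(s^\kappa b)\leq O(s^{2\kappa}t^{-4/3})$. Integration over $t\geq s$ shows that the expectation of $F$ at time $s$ is at least $\|\psi\|^2-O(s^{-1/6})$.

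\emph{Step 2.} Let $\phi\in C_0^\infty$ and $u=f_0U_1\phi$. We claim that
\begin{equation}\label{moment}
\|\min(|z^a|/t,1)Fu(t)\|\lesssim t^{-\kappa/4}.
\end{equation}
Choose a smooth nondecreasing $g$ with $g=0$ on $(-\infty,1]$, $g=1$ on $[2,\infty)$ and $w=(gg')^{1/2}$ smooth. Let $R=T^{1-\kappa/2}$ and $T^{1/2}\leq t\leq T$, and evaluate $g,g',w$ at $\rho_t/R$. We have $(\bD g)u=R^{-1}g'bu+O(R^{-1}t^{-2/3})$. The commutators of $g,g',w$ with $b$ and $F$ are $O(t^\kappa/R)$, and $bF\leq2t^{-\kappa}$. Hence by \eqref{DF}
$$\frac d{dt}\langle gu,Fgu\rangle\leq\frac2R\langle wu,bFwu\rangle+O(t^{-7/6}+R^{-1}t^{-\kappa})\lesssim t^{-7/6}+R^{-1}t^{-\kappa}.$$
At $t=T^{1/2}$ we have $\|gu\|\lesssim T^{1/2}/R$. Thus $\langle gu,Fgu\rangle\lesssim T^{-\kappa/2}$ at $t=T$, and \eqref{moment} follows.

\emph{Step 3.} By \eqref{DF}, $f_0\tilde cf_0$ is integrable along both evolutions. By \eqref{moment}, $(I_1-I_2)Ff_0U_1\phi$ has integrable norm for $\phi\in C_0^\infty$. So $U_2^*f_0Ff_0U_1$ converges strongly. By Step 1 and $[F,f_0]\to0$, the vector $U_2^*f_0^2U_1\psi$ converges. Finally $\sup_t\|(1-f_0^2)U_1\psi\|\to0$ as $f_0$ increases to $1$.
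\end{proof}

Let $\chi$ be a smooth even function on $\R$ with $\chi=0$ near $0$ and $\chi=1$ outside $[-\epsilon,\epsilon]$. Let $U_1,U_2,U_3$ be generated by $H_a+I_l(t)$, $l=1,2,3$, with $U_l(1)=e^{-iH_a}$, where
\begin{gather*}
I_1(t,y,z)=\sum\chi\Big(\frac{z_i-z_j}t\Big)V_{ij},\qquad I_2(t,y,z)=I_1(t,y,z_a),\\
I_3(t)=\frac1t\sum_{\{C,C'\}}Q_CQ_{C'}\frac{\chi(p_C-p_{C'})}{|p_C-p_{C'}|}.
\end{gather*}
The first sum is over the pairs in different clusters. The evolutions $U_1,U_2$ satisfy the hypothesis of Lemma \ref{Der}.

\begin{lem}\label{charge}
$U_3^*U_2$ and $U_2^*U_3$ converge strongly.
\end{lem}
\begin{proof}
Let $U$ be $U_2$ or $U_3$ and $\phi\in C_0^\infty$. We show that $\|(I_2-I_3)U\phi\|$ is integrable. For $C\in a$ and a smooth function $\varphi$ on $\R^2$ consider
$$N_\varphi=\sum_{j\in C}\big(Bq_j\varphi(y_j)+(\nabla\varphi)^\perp(y_j)\cdot\pi_j\big).$$
Since $i[\pi_j^2/2m_j,\pi_j]=-q_jB\pi_j^\perp/m_j$, the terms with one derivative of $\varphi$ cancel in the commutator with the kinetic energy. The remaining terms have the form $\partial^2\varphi$, $\partial^2\varphi\,\pi\pi$ or $\partial^3\varphi\,\pi$. For $i,j\in C$ the commutator with $V_{ij}$ is bounded by a constant times $|\nabla\varphi(y_i)-\nabla\varphi(y_j)||x_i-x_j|^{-2}$, hence by a constant times $\|\partial^2\varphi\|_\infty|x_i-x_j|^{-1}$. The commutator with $I_2$ is $O(t^{-2}\|\nabla\varphi\|_\infty)$, and that with $I_3$ vanishes.

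Take $\varphi=e^{i\eta\cdot y/T}-1$ and integrate from $1$ to $T$. For the Fourier transform $n_C(\xi)=\sum_Cq_je^{i\xi\cdot y_j}$ of the charge density we get
\begin{equation}\label{diffusive}
\|(n_C(\eta/T)-Q_C)U(T)\phi\|\lesssim\langle\eta\rangle^3/T .
\end{equation}
The part of $I_2$ which belongs to $\{C,C'\}$ equals
$$\frac{\chi(\sigma)}{2\pi t}\int_{\R^2}\frac{e^{-|\sigma||\eta|}}{|\eta|}\,n_C(\eta/t)\,n_{C'}(-\eta/t)\,d\eta,\qquad\sigma=\frac{z_C-z_{C'}}t .$$
By \eqref{diffusive} we may replace it by $Q_CQ_{C'}\chi(\sigma)/(t|\sigma|)$ with an error $O(t^{-2})$ on $U\phi$. Moreover $\bD(z_a-tp_a)=O(t^{-1})$, so $\|(z_a/t-p_a)U\phi\|\lesssim t^{-1}\log2t$. By Fourier transform of $\chi(\sigma)/|\sigma|$ we may therefore replace $\sigma$ by $p_C-p_{C'}$ with an error $O(t^{-2}\log2t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Let $Z_a'$ be the subset of $Z_a$ where different clusters have different coordinates. The spaces $\cH_a=\Ran1(p^+\in Z_a')$ are orthogonal and span $\cH$. Let $\psi\in\cH_a$ have compact $p^+$-support in $Z_a'$. By Lemma \ref{convex} there is an admissible $J$, equal to $1$ near this support, such that $|z_i-z_j|>2\epsilon$ on $\supp J$ for $i,j$ in different clusters. Lemmas \ref{velocity}, \ref{Der} and \ref{charge} give successively vectors $\psi_l$ with
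$$e^{-itH}\psi-U_l(t)\psi_l\to0,\qquad l=1,2,3 .$$
Under $U_3$ the variable $z^a$ evolves as under $H_a$, and $z_a/t$ tends to $p_a$. Hence $\psi_3\in\Ran\Pi_0^a$, and $\psi_3$ has the same compact support with respect to $p_a$. So $U_3(t)\psi_3=U_a(t)\psi_3$.

Conversely, start with $\psi_3\in\Ran\Pi_0^a$ of compact $p_a$-support in $Z_a'$. The same lemmas in the reverse order show that $e^{itH}U_a(t)\psi_3$ converges to a vector of $\cH_a$. By density the limit of $e^{itH}U_a(t)\Pi_0^a$ exists and has range $\cH_a$.
\end{proof}

\section{Invariant states and energy bands}
Let $A=\Re(z\cdot p)$ and $\Gamma=i[H,A]=p^2-\sum(z_i-z_j)\partial_{z_i}V_{ij}$. This operator is $H$-bounded.

An \emph{invariant state} is a state $\omega$ on $\mathcal L(\cH)$ such that $\omega(e^{itH}Xe^{-itH})=\omega(X)$ for all $X$ and $t$, and $\omega(f(H))=1$ for some $f\in C_0^\infty(\R)$ with $0\leq f\leq1$. For $H$-bounded $X$ we write $\omega(X)=\omega(f(H)Xf(H))$. Limits along ultrafilters give two examples: limits of time averages, and limits of unit vectors with $(H-\lambda)u_n\to0$.

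We work in the GNS representation of $\omega$, with cyclic vector $\Psi$, and omit the symbol of the representation. There the strong limits $F_{ij}=\lim_{R\to\infty}1(|x_i-x_j|\leq R)$ exist. They are commuting projections with $F_{ij}F_{jl}\leq F_{il}$. Let $E_a$ be the product of the $F_{ij}$ over the pairs within the clusters of $a$ and of the $1-F_{ij}$ over the other pairs. Then $\sum_aE_a=1$.

We call $X\in\mathcal L(\cH)$ \emph{quasi-local} if $\|[X,\chi((x_i-x_j)/R)]\|\to0$ as $R\to\infty$ for all $i,j$ and $\chi\in C_0^\infty(\R^3)$. Such operators commute with every $E_a$. Examples are the $C_0$-functions of $H_a$, $H^C$, $K_C$ (for neutral $C$) and $p_a$, and the operators $f(H)\Gamma f(H)$ and $f(H)\pi_jf(H)$.

Let $\xi\in\Xi_a$ be the collection of $p_a$ and of the pseudomomenta of the neutral clusters of $a$. Let $h_a(\xi)=p_a^2/2+\sum_Ch^C$ act on $\cG^a=\bigotimes_C\cG^C$. A bounded norm continuous function $X:\Xi_a\to\mathcal L(\cG^a)$ defines an operator on $\cH$.

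\begin{lem}\label{states}
We have $E_ag(H)=E_ag(H_a)$ for $g\in C_0(\R)$. There is a measure $\mu_a$ on the triples $(\xi,\lambda,u)$, where $u$ is a unit eigenvector of $h_a(\xi)$ with eigenvalue $\lambda$, such that
\begin{equation}\label{rep}
\langle E_a\Psi,XE_a\Psi\rangle=\int\langle u,X(\xi)u\rangle\,d\mu_a
\end{equation}
for every $X$ as above. Moreover $\omega(\Gamma)=\sum_a\int|p_a|^2d\mu_a$.
\end{lem}
\begin{proof}
The operator $V_{ij}(H_a+i)^{-1}$ is the norm limit of its cutoffs to $|x_i-x_j|\leq R$. So it is annihilated by $E_a$ if $i,j$ lie in different clusters. The resolvent identity gives the first claim.

Let $\mathfrak A$ be the algebra of the continuous functions on $\Xi_a$, vanishing at infinity, whose values are compact operators on $\cG^a$. It contains $\prod_C1(|x^C|\leq R)f(H_a)$. Indeed, by \eqref{KL} the pseudomomentum of a neutral cluster is bounded by $\sum|\pi_j|$ plus a constant times $|x^C|$. These operators applied to $E_a\Psi$ converge to $E_a\Psi$ as $R\to\infty$. Hence the left-hand side of \eqref{rep} is determined by its restriction to $\mathfrak A$. Like every positive functional on $\mathfrak A$, it has the form $\int\operatorname{tr}(\varrho(\xi)X(\xi))\,d\nu(\xi)$ with density matrices $\varrho(\xi)$.

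By the first claim $e^{-itH_a}E_a\Psi=E_ae^{-itH}\Psi$. Since $\omega$ is invariant, the functional is invariant under $e^{-itH_a}$. Thus for almost every $\xi$ the compact operator $\varrho(\xi)$ commutes with $h_a(\xi)$, and the two can be diagonalized together. This proves \eqref{rep}.

On $\Ran E_a$ we may drop the intercluster terms of $\Gamma$. What remains is $p_a^2$ plus the commutator of $\sum_Ch^C$ with the generator of dilations in $Z^a$. The latter has expectation zero in $u$ by the virial theorem.
\end{proof}

An eigenvector of $h_a(\xi)$ is a combination of tensor products of eigenvectors of the operators $h^C$. So $\lambda-p_a^2/2$ is a sum of eigenvalues of the clusters. If all clusters are charged, it lies in a countable set.

Now let $C$ be a neutral cluster without smaller neutral subsets, and write $h=h^C$. A \emph{band} consists of an open set $O\subset\R^2\setminus\{0\}$, a function $\lambda(k)$ and unit vectors $\phi(k)$ with $h(k)\phi(k)=\lambda(k)\phi(k)$ for $k\in O$. We require that $\lambda$ is a real analytic function of $|k|$ with $\nabla\lambda\neq0$, and that $\langle x^C\rangle^2\phi(k)$ is smooth in $k$. The eigenvalue may be embedded in the continuous spectrum.

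\begin{lem}\label{bands}
There are a countable set $\cE_C\subset\R$ and countably many bands with the following property. Every eigenvector of $h(k)$ with an eigenvalue $\lambda\notin\cE_C$ is a linear combination of the vectors $\phi(k)$ of the bands with $\lambda(k)=\lambda$.
\end{lem}
\begin{proof}
We use dilations along the field as in Aguilar--Combes \cite{AC} and Balslev--Combes \cite{BC}, with a Mourre estimate as input (cf.\ \cite{EMR}). Analytic dependence of the eigenvalues on $k$ is also basic to \cite{GL3}.

\emph{Step 1.} Let $\mathcal T$ be the countable set of the sums of eigenvalues of the clusters in the nontrivial decompositions of $C$; these clusters are all charged. Fix $k_0$ and $\lambda_0\notin\mathcal T$. We claim that for some $c,M>0$
\begin{equation}\label{Mourre}
\langle u,\Gamma u\rangle+M\|(h(k_0)-\lambda_0)u\|^2+M\|1(|x^C|\leq M)u\|^2\geq c\|u\|^2 .
\end{equation}
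This is the Mourre estimate of G\'erard and \L aba \cite{GL1}, and it follows from Lemma \ref{states}. If it fails, there are unit vectors $u_n$ with $(h(k_0)-\lambda_0)u_n\to0$, $u_n\to0$ locally, and $\limsup\langle u_n,\Gamma u_n\rangle\leq0$. Multiply them by normalized functions of $k$ which concentrate at $k_0$. We obtain an invariant state for $H^C$ with $\omega(\Gamma)\leq0$, in which the one-cluster decomposition has no mass. For the other decompositions $\lambda_0-p_a^2/2\in\mathcal T$, so $p_a\neq0$ almost everywhere. This contradicts Lemma \ref{states}.

\emph{Step 2.} Let $\eta\cdot x$ be a linear function of the relative coordinates, and set
$$h(k,\eta,\theta)=e^{i\theta A}e^{i\eta\cdot x}h(k)e^{-i\eta\cdot x}e^{-i\theta A}.$$
The potentials become $q_iq_j(|y_i-y_j|^2+e^{2\theta}(z_i-z_j)^2)^{-1/2}$. So this is an analytic family of type (A) for small complex $\theta$, and $\partial_\theta h=-\Gamma$ at $\eta=\theta=0$. Choose $\epsilon>0$ small and then $\vartheta>0$ much smaller. Let $w=(h(k_0,0,i\vartheta)-\zeta)u$ with $|\zeta-\lambda_0|<\epsilon$. Then $\|(h(k_0)-\lambda_0)u\|\lesssim\|w\|+\epsilon\|u\|$ and
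$$-\Im\langle u,w\rangle=\vartheta\langle u,\Gamma u\rangle+\Im\zeta\,\|u\|^2+O(\vartheta^2)(\|u\|^2+\|w\|^2).$$
Together with \eqref{Mourre} this gives $\|u\|\lesssim\|w\|+\|1(|x^C|\leq M)u\|$ for $\zeta$ in
$$\mathcal O=\{|\zeta-\lambda_0|<\epsilon,\ \Im\zeta>-c\vartheta/2\}.$$
Thus $h(k_0,0,i\vartheta)-\zeta$ is semi-Fredholm on $\mathcal O$. It is invertible at $\zeta=\lambda_0+i\epsilon/2$, so its spectrum in $\mathcal O$ is discrete. All this persists for real $(k,\eta)$ near $(k_0,0)$.

Let $u,u'$ have compact spectral support with respect to $A$. Then
$$\langle u',(h(k,\eta,0)-\zeta)^{-1}u\rangle=\langle e^{\vartheta A}u',(h(k,\eta,i\vartheta)-\zeta)^{-1}e^{-\vartheta A}u\rangle$$
for $\zeta$ near $\lambda_0+i\epsilon/2$ by analyticity in $\theta$, and hence in the upper half of $\mathcal O$. Comparing poles, we see that the two operators have the same real eigenvalues in $\mathcal O$ with the same multiplicities. Their spectral projections $P$ and $P_+$ satisfy $P_+=e^{-\vartheta A}Pe^{\vartheta A}$ as forms on such vectors. The Poisson formula in the strip $|\Im\theta|\leq\vartheta$ gives
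\begin{equation}\label{Poisson}
P=\int_\R e^{i\tau A}(P_++P_+^*)e^{-i\tau A}\,\frac{d\tau}{4\vartheta\cosh(\pi\tau/2\vartheta)} .
\end{equation}

\emph{Step 3.} By rotation invariance the eigenvalues depend only on $|k|$. Let $k_0\neq0$. The eigenvalues of $h(k,0,i\vartheta)$ near $\lambda_0$ are those of a finite matrix which is analytic in $|k|$. For $|k|$ close to $|k_0|$ and different from it, they form finitely many disjoint analytic branches of constant multiplicity \cite[Chapter II]{Ka}. Countably many such neighborhoods cover all $(k_0,\lambda_0)$ with $k_0\neq0$ and $\lambda_0\notin\mathcal T$. Let $\cE_C$ consist of $\mathcal T$, the eigenvalues of $h(0)$ and of the countably many $h(k_0)$, the real values of the branches which are not identically real, and the critical values of the real branches. This set is countable.

Any other eigenvalue lies on a real branch $\lambda(k)$ with $\nabla\lambda\neq0$. For real $(k,\eta)$ nearby, $\lambda(k)$ is an eigenvalue of $h(k,\eta,0)$ of constant multiplicity. So $P_+(k,\eta)$ is the Riesz projection for a fixed circle and is analytic in $(k,\eta)$. By \eqref{Poisson}, $P(k,\eta)=e^{i\eta\cdot x}P(k,0)e^{-i\eta\cdot x}$ is smooth in $(k,\eta)$. Hence $\langle x^C\rangle^2P(k,0)u$ is smooth in $k$ for $u\in C_0^\infty$. Orthonormalizing finitely many such vectors locally in $k$, we obtain the bands.
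\end{proof}

The next lemma is needed only in the two-atom case. Let $D$ be a neutral pair, $h=h^D$ and $e\in\R^2$. We say that $(k_0,\lambda_0)$ is \emph{at rest in the direction $e$} if $\langle u,e\cdot\nabla h(k_0)u\rangle=0$ for all $u\in\ker(h(k_0)-\lambda_0)$. The kernel may be trivial.

\begin{lem}\label{rest}
\begin{itemize}
\item[(1)] If $k_0\neq0$, then $(k_0,\lambda_0)$ is at rest in the direction $k_0^\perp$. For fixed $\lambda_0$ it is at rest in all directions unless $|k_0|$ lies in a countable set.
\item[(2)] Let $(k_0,\lambda_0)$ be at rest in the direction $e$, and let $\epsilon>0$. Then there is a self-adjoint $G(k)$, $k\in\R^2$, bounded with all derivatives, such that $\|e\cdot\nabla G\|\leq\epsilon$ and $g(k,h(k))G(k)=g(k,h(k))h(k)$ for all $g$ supported sufficiently close to $(k_0,\lambda_0)$.
\end{itemize}
\end{lem}
\begin{proof}
(1) Suppose that $u_n\to u$ are eigenvectors of $h(k_n)$ and $h(k_0)$ with the same eigenvalue, and that $k_n\to k_0$ from the direction $e$. Then $\langle u_n,(h(k_n)-h(k_0))u\rangle=0$ gives $\langle u,e\cdot\nabla h(k_0)u\rangle=0$. For $e=k_0^\perp$ we obtain $u_n$ by rotating $u$. For the radial direction, suppose that there were uncountably many exceptional pairs $(k,u)$ with different $k$ on a ray. By separability one of them would be a limit of others, a contradiction.

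(2) Let $v=e\cdot\nabla h(k)$ and $1_\Delta=1(h(k)\in\Delta)$. First we show that $\|1_\Delta v1_\Delta\|\to0$ as $k\to k_0$ and $\Delta$ shrinks to $\lambda_0$. Otherwise we obtain, as in Step 1 above, an invariant state for $H^D$ concentrated at $(k_0,\lambda_0)$ with $\omega(v)\neq0$. In \eqref{rep} the one-cluster term vanishes by hypothesis. The other term vanishes because $\pi_j$ is a multiple of $i[\pi_j^2,\pi_j^\perp]$ and so has expectation zero in the eigenvectors of two independent particles. This is a contradiction.

Take a real $\varphi\in C_0^\infty(\R)$ with $\varphi(s)=s$ near $0$, and set $G_0(k)=\lambda_0+\delta\varphi((h(k)-\lambda_0)/\delta)$. The derivative $e\cdot\nabla G_0$ is linear in $v$. By the Fourier transform, $1_\Delta v1_\Delta$ contributes $O(\|1_\Delta v1_\Delta\|)$ uniformly in $\delta$. By the Helffer--Sj\"ostrand formula, the rest of $v$ contributes $O(\delta)$ for fixed $\Delta$, since one of the two resolvents is then bounded. Thus $\|e\cdot\nabla G_0\|\leq\epsilon$ on a small square around $k_0$ with a side parallel to $e$. Put $G=G_0\circ r$. Here $r$ maps $\R^2$ into this square, is the identity near $k_0$, and acts on each of the two coordinates by a smooth function with derivative in $[0,1]$, constant outside a compact set.
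\end{proof}

\section{Proof of Theorem \ref{zero}}
We write $\psi_t=e^{-itH}\psi$. Let $b=\{C,D\}$ be a two-cluster decomposition. A \emph{moving channel} is a bounded operator $W$ from $\cH^C\otimes\cH^D$ to a Hilbert space on which there are self-adjoint operators $\sy$, $G$ and $H'$ such that
$$W(H^C+H^D)=(G+H')W,\qquad i[G,\sy]\geq2c>0 .$$
We require that $H'$ commutes with $G$ and $\sy$, and that $e^{i\tau\sy}Ge^{-i\tau\sy}-G$ is a smooth function of $\tau$ with values in the bounded operators. We extend $W$ to $\cH$ by the identity on $L^2(Z_b)$.

\begin{lem}[propagation estimate]\label{prop}
Let $W$ be a moving channel and $\psi\in\cD(H)\cap\Ran\Pi_0$. Suppose that $\sigma_t=WI_b\psi_t$ satisfies $\sup_{t\geq0}\|\langle\sy\rangle^2\sigma_t\|<\infty$. Then, as $t\to\infty$,
\begin{equation}\label{estimate}
\|W\psi_t\|\lesssim o(1)+\int_{-t}^\infty\min\big(\langle s\rangle^{-2},\|\sigma_{t+s}\|\big)\,ds .
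\end{equation}
\end{lem}
\begin{proof}
We first prove a minimal velocity estimate of the type found in Skibsted \cite{Sk1}:
\begin{equation}\label{minimal}
\|1(\pm\sy\leq0)e^{\mp isG}\langle\sy\rangle^{-2}\|\lesssim\langle s\rangle^{-2},\qquad s\geq0 .
\end{equation}
Let $\hat\eta\in C_0^\infty(\R)$ be real, even and equal to $1$ near $0$. Set
$$G_s=\int e^{i\tau\sy}Ge^{-i\tau\sy}s^{1/2}\eta(s^{1/2}\tau)\,d\tau,\qquad\int\eta=1 .$$
Since the moments of $\eta$ vanish, $G_s-G$ and $[G_s-G,\sy]$ are $O(s^{-\infty})$. The conjugates of $G_s$ by $e^{i\tau\sy}$ are entire in $\tau$. For $l=s^{-3/4}$ we have $e^{-l\sy}G_se^{l\sy}=G_s-il\cdot i[G_s,\sy]+O(l^2)$. Hence $\|e^{-l\sy}e^{-isG_s}e^{l\sy}\|\leq e^{-3cls/2}$ for large $s$, and
$$\|1(\sy\leq0)e^{-isG}1(\sy\geq-cs)\|\leq e^{-cls/2}+O(s^{-\infty}).$$
This gives \eqref{minimal} for the upper sign. The other sign is symmetric.

Let $H_1=G+H'+p_b^2/2$ and $w_t=W\psi_t$. Then $i\partial_tw_t=H_1w_t+\sigma_t$, and so
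$$w_t=e^{-itH_1}w_0-i\int_0^te^{-isH_1}\sigma_{t-s}\,ds=e^{iSH_1}w_{t+S}+i\int_0^Se^{isH_1}\sigma_{t+s}\,ds .$$
We apply $1(\sy\leq0)$ to the first expression. By \eqref{minimal} and density, $1(\sy\leq0)e^{-itH_1}w_0\to0$. We apply $1(\sy>0)$ to the second expression and let $S\to\infty$. Along $w_{t+S}$ we have $z_b/S\to0$. Under $e^{-iSH_1}$ the quotient $z_b/S$ tends to $p_b$, which has trivial kernel. Therefore $e^{iSH_1}w_{t+S}\to0$ weakly. Estimating both integrals by \eqref{minimal} we obtain \eqref{estimate}.
\end{proof}

The next lemma is an Agmon-type estimate in a sector of fixed angular momentum. Let
$$\Phi=\Big(1+\Big|\sum_jq_jy_j\Big|^2+\langle y\rangle^{-2}\Big|\sum_jq_j|y_j|^2\Big|^2\Big)^{1/2}.$$

\begin{lem}\label{confine}
Let $\psi$ be an eigenvector of $L$ with bounded spectral support with respect to $H$ and $K^2$. Then $\Phi^n\psi_t$ and $|x_i-x_j|^{-1}\Phi^n\psi_t$ are bounded uniformly in $t$ for every $n$.
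\end{lem}
\begin{proof}
Let $\mathfrak q$ be the form of $\tilde H=H+K^2+M$ with $M$ large. On the given eigenspace of $L$, \eqref{KL} and Hardy's inequality give
$$\|\Phi u\|^2+\sum_{i<j}\||x_i-x_j|^{-1}u\|^2\lesssim\mathfrak q[u].$$
Let $\mathcal V$ be the space of the vectors with the same eigenvalue of $L$ and spectral support in the same bounded set. It is invariant under $e^{-itH}$ and $\tilde H$, and $\tilde H$ is bounded on it. Suppose that $\|\Phi^nu\|\lesssim\|u\|$ on $\mathcal V$. The function $\Phi$ is Lipschitz and rotation invariant. So for $F=\min(\Phi,R)^n$ the localization formula gives
$$\mathfrak q[Fu]=\Re\langle Fu,F\tilde Hu\rangle+O(\|\Phi^{n-1}u\|^2)\lesssim\|u\|^2$$
uniformly in $R$. We let $R\to\infty$ and argue by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Suppose that $\Pi_0\neq\Pi$, and take a unit vector $\psi\in\Ran(\Pi_0-\Pi)$ of bounded energy. If $Q\neq0$, then $K^2$ has pure point spectrum, and we take $\psi$ to be an eigenvector of $L$ and $K^2$. This is possible because these operators commute with $\Pi_0$ and $\Pi$. Let $\omega$ be the limit of $T^{-1}\int_0^T\langle\psi_t,\cdot\,\psi_t\rangle\,dt$ along an ultrafilter as $T\to\infty$.

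\emph{Step 1: the structure of $\omega$.} Let $\chi_T=\chi(|z|/T)$, where $\chi\in C_0^\infty(\R)$ equals $1$ near $0$. Since $\psi\in\Ran\Pi_0$,
$$\epsilon_T:=T^{-1}+\sup_{0\leq t\leq T}\|\min(|z|/T,1)\psi_t\|\to0 .$$
For $0\leq t\leq T$ the expectation of $\chi_TA\chi_T$ is $O(T\epsilon_T)$, and its derivative is $\langle\psi_t,\Gamma\psi_t\rangle+O(\epsilon_T)$. Hence $\omega(\Gamma)=0$. By Lemma \ref{states}, $p_a=0$ almost everywhere for every $\mu_a$.

The distribution of $H$ in $\omega$ is the spectral measure of $\psi$, which has no atoms. Therefore
\begin{equation}\label{nomass}
E_a\Psi=0\quad\text{if $a$ has one cluster or only charged clusters.}
\end{equation}
In the first case this is the RAGE theorem, applied for each $k$ if $Q=0$. In the second case the energy $\lambda$ takes only countably many values.

Let $\cE$ be the countable set formed by the eigenvalues of the charged clusters and by the sets $\cE_C$ of the neutral proper subsystems (see Remark \ref{examples}). Almost everywhere $\lambda$ is not a finite sum of elements of $\cE$. So some neutral cluster has an eigenvalue outside $\cE$. For a band $(O,\lambda,\phi)$ of $C$ and $g\in C_0^\infty(O)$ define
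$$W_C:\cH^C\to L^2(\R^2),\qquad(W_Cu)(k)=g(k)\langle\phi(k),u(k)\rangle .$$
By Lemma \ref{bands} and \eqref{rep} there are a decomposition $a$, a neutral cluster $C\in a$, a band and a function $g$ such that
\begin{equation}\label{mass}
W_C^*W_CE_a\Psi\neq0 .
\end{equation}
Since $\langle x^C\rangle^2\phi$ is smooth, $W_C^*W_C$ is quasi-local and
\begin{equation}\label{Wbound}
\|\langle Y_C\rangle^2W_C\langle Y_C\rangle^{-2}\langle x^C\rangle^2\|<\infty .
\end{equation}

\emph{Step 2: the contradiction we aim at.} Let $D$ be the complement of $C$, and $b=\{C,D\}$. For $i\in C$ and $j\in D$ the operator $X=\langle x^C\rangle^{-1}V_{ij}f(H)$ is quasi-local. We have $E_{a'}X=0$ unless $C\cup\{j\}$ lies in one cluster of $a'$. By Assumption \ref{ass} such a decomposition $a'$ has one cluster or only charged clusters. So $X\Psi=0$ by \eqref{nomass}. Consequently, if $W\langle x^C\rangle$ is bounded, the time average of $\|WI_b\psi_t\|^2$ tends to $0$ along the ultrafilter.

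If $W$ also satisfies the hypotheses of Lemma \ref{prop}, we average \eqref{estimate} over $t\in[0,T]$. The part $|s|\leq S$ of the integral contributes nothing in the limit, and the rest is $O(1/S)$. Hence $\omega(W^*W)=0$. It remains to find such a $W$ with $\omega(W^*W)>0$.

\emph{Step 3: $D$ is definite.} In this case $Q\neq0$. By a partition of unity we may assume that $\supp g$ is small. Then $\lambda$ extends from $\supp g$ to a smooth function $G$ on $\R^2$, affine outside a compact set, with $e\cdot\nabla G\geq2c$ for some $e$. So $W=W_C\otimes1$ is a moving channel with $\sy=e\cdot Y_C$ and $H'=H^D$. By \eqref{mass} and quasi-locality, $\omega(W^*W)>0$.

We verify the bound on the source. Let $y_D=(y_j)_{j\in D}$. We claim that
\begin{equation}\label{definite}
|y_D|^2\lesssim\Big|\sum_Dq_j|y_j|^2\Big|+\Big|\sum_Dq_jy_j\Big|^2 .
\end{equation}
This is clear if all charges in $D$ have the same sign. Otherwise let $q_0$ be the dominating charge, and let $Q'<|q_0|$ be the sum of the moduli of the others. If $\sum_Dq_jy_j=0$, the Cauchy--Schwarz inequality gives $|q_0||y_0|^2\leq(Q'/|q_0|)\sum_{j\neq0}|q_j||y_j|^2$. So the right-hand side of \eqref{definite} vanishes only at $y_D=0$, and \eqref{definite} follows by homogeneity.

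Let $\Theta=\Phi+|x^C|$. Since $C$ is neutral, $|\sum_Cq_jy_j|\lesssim|x^C|$ and $|\sum_Cq_j|y_j|^2|\lesssim|x^C|\langle y\rangle$. Hence \eqref{definite} gives $|y_D|^2\lesssim\Theta\langle y\rangle$, and so
$$|y_D|\lesssim\Theta+(\Theta\langle Y_C\rangle)^{1/2}.$$
Where $\Theta/\langle Y_C\rangle$ is small we therefore have $|y_D|+|x^C|\leq|Y_C|/2$, and neutrality gives $|I_b|\lesssim|x^C||Y_C|^{-2}$. Elsewhere $\langle Y_C\rangle\lesssim\Theta$. In both regions
$$\langle Y_C\rangle^2|I_b|\lesssim\langle x^C\rangle^2\Phi^2\Big(1+\sum|x_i-x_j|^{-1}\Big).$$
By \eqref{Wbound} and Lemma \ref{confine}, $\langle\sy\rangle^2WI_b\psi_t$ is bounded. This contradicts Step 2.

\emph{Step 4: the two-atom case.} Now $C$ and $D$ are neutral pairs. Let $\nu$ be the joint distribution of $(k,k',\lambda')=(K_C,K_D,H^D)$ in the vector \eqref{mass}. On this vector $p_b=0$ and $H=H_b$. So the distribution of $(k+k',\lambda(k)+\lambda')$ is absolutely continuous with respect to the joint spectral measure of $(K,H)$ for $\psi$. The latter is absolutely continuous in $K$ and has no atoms in the energy for fixed $K$. Thus:
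\begin{itemize}
\item[$(*)$] A Borel set is $\nu$-null if on it $\lambda(k)+\lambda'$ takes countably many values for each value of $k+k'\neq0$.
\end{itemize}

Suppose first that for some point of $\supp\nu$ and some $e$ we have $e\cdot\nabla\lambda(k)>0$, while $(k',\lambda')$ is at rest in the direction $e$. We take $g$ supported near $k$ and put $W=W_C\otimes g_1(K_D)g_2(H^D)$, with $g_1,g_2$ supported near $k',\lambda'$. All three functions equal $1$ near these points, so $\omega(W^*W)>0$. By Lemma \ref{rest}(2) and the extension of $\lambda$ used in Step 3, $W$ is a moving channel with $\sy=e\cdot(Y_C-Y_D)$ and $H'=0$.

Suppose next that there is no such point. Since $\nabla\lambda(k)$ is a nonzero multiple of $k$, Lemma \ref{rest}(1) shows that $k$ and $k'$ are parallel on $\supp\nu$. It also shows that $\lambda'\in\cE$ occurs there only for countably many $|k'|$. By $(*)$, $\lambda'\notin\cE$ almost everywhere. If $D$ were split in $a$, then $p_a=0$ would give $\lambda'\in\cE$. Hence $a=b$, and by Lemma \ref{bands} the pair $D$ lies on one of its bands $\lambda_D$ with positive measure. For fixed $K\neq0$ the function $\lambda(k)+\lambda_D(K-k)$ is analytic on an open subset of the line $\R K$, so it has countably many critical values. By $(*)$, $\nabla\lambda(k)\neq\nabla\lambda_D(k')$ almost everywhere on this band. Thus $W=W_C\otimes W_D$, with suitable cutoffs of small support, satisfies $\omega(W^*W)>0$. It is a moving channel with $\sy=e\cdot(Y_C-Y_D)$ for some $e$ and $H'=0$.

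In both cases let $\Theta=1+|x^C|+|y^D|$. By the neutrality of $C$,
$$\langle Y_C-Y_D\rangle^2|I_b|\lesssim\Theta^2\Big(1+\sum|x_i-x_j|^{-1}\Big).$$
The operator $\langle\sy\rangle^2W\langle Y_C-Y_D\rangle^{-2}\Theta^2$ is bounded. For band operators this follows as \eqref{Wbound} did. For $g_1(k')g_2(h^D(k'))$ we use $B\sum_Dq_jy_j^\perp=k'-\sum_D\pi_j$. It shows that $|y^D|^2$ is $h^D(k')$-bounded, so that $g_2(h^D(k'))$ and its derivatives in $k'$ remain bounded after multiplication by $\langle y^D\rangle^2$. Hence $\langle\sy\rangle^2WI_b\psi_t$ is bounded, and again we contradict Step 2.
\end{proof}

\section{Concluding remarks}
We have not proved asymptotic completeness for arbitrary charges. By Theorem \ref{reduction} it holds for a given system if and only if $\Pi_0^C=\Pi^C$ for the system and all its subsystems. Our proof of this equality uses Assumption \ref{ass} in two ways.

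(i) It guarantees that a neutral cluster meets the other particles only in a bounded transversal region. If the complement is not definite, opposite charges can stay far apart at fixed angular momentum, and a neutral atom could bounce between them. This occurs for neutral diatomic molecules other than four-body systems, and for negative molecular ions.

(ii) It guarantees that neutral clusters have no smaller neutral subsystems, so that the set $\mathcal T$ in Lemma \ref{bands} is countable. For a cluster such as the hydrogen molecule inside a larger system the thresholds fill intervals, and we do not know whether its embedded eigenvalues lie on analytic bands.

\end{document}
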